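\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\rot}{\mathsf k}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Strong unique continuation in step two]{On the quasi-analyticity of the analytic vectors and the strong unique continuation for sub-Laplacians of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zeros of infinite order of the analytic vectors of
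\[
P=-\sum_{j=1}^{m}X_j^2 ,
\]
where the real vector fields $X_j$ satisfy H\"ormander's condition and generate a nilpotent Lie algebra of step two. In general these vectors are no better than Gevrey of order $2$. We prove that they form a quasi-analytic class nevertheless. It follows that on every Carnot group of step two the harmonic functions have the strong unique continuation property and a locally bounded Almgren frequency. This settles in step two a problem of N.~Garofalo and K.~Rotz, whose answer was known for M\'etivier groups. On all the other groups of step two we show that the order of a zero can be exponentially large with respect to the doubling index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The starting point of this paper is the work \cite{CD} of G.~Chinni and M.~Derridj. There a subelliptic estimate is applied repeatedly, so that bounds on the iterates $P^Nu$ become Gevrey bounds on the Fourier transform of a localization of $u$. We apply this idea to a question of uniqueness. We consider
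\begin{equation}\label{P}
P=-\sum_{j=1}^{m}X_j^2
\end{equation}
on a connected open set $\Omega\subset\R^d$, where the $X_j$ are smooth real vector fields such that
\begin{equation}\label{H}
\begin{gathered}
[X_i,[X_j,X_k]]=0\quad\text{for all } i,j,k,\\
\text{the fields $X_j$ and $[X_j,X_k]$ span $\R^d$ at every point.}
\end{gathered}
\end{equation}
The main examples are the sub-Laplacians on Carnot groups of step two. We want to decide whether a non-zero solution of $Pu=0$, or more generally a non-zero analytic vector of $P$, can vanish to infinite order at a point.

For elliptic operators with analytic coefficients this is excluded by the theorem of T.~Kotake and M.~S.~Narasimhan (\cite{KN}, 1962), because the analytic vectors are analytic. For sums of squares of analytic vector fields satisfying the condition of L.~H\"ormander (\cite{Ho}, 1967), J.-M.~Bony (\cite{Bo}, 1969) proved that a non-zero solution cannot vanish on an open set. H.~Bahouri (\cite{Ba}, 1986) showed that even this may be destroyed by a smooth potential.

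On the groups that now bear his name, G.~M\'etivier (\cite{Me}, 1980) proved that the harmonic functions are analytic, so their zeros have finite order. On the other groups of step two there are non-analytic harmonic functions, of the kind found by M.~S.~Baouendi and C.~Goulaouic (\cite{BG}, 1972). The results on iterates of M.~Derridj (\cite{De}, 2020; see also \cite{Ta}) and of Chinni and Derridj (\cite{CD22}, 2022; \cite{CD}, 2024) place the analytic vectors in a Gevrey class. Such a class contains functions with compact support, so by itself it gives no uniqueness.

A second approach uses frequency functions and Carleman estimates. It begins with N.~Garofalo and E.~Lanconelli (\cite{GL}, 1990) on the Heisenberg group. For the Baouendi--Grushin operator it gives strong unique continuation (\cite{Ga93}, 1993; see \cite{BaGa}, 2026, for recent progress). N.~Garofalo and K.~Rotz (\cite{GR}, 2015) studied a frequency of Almgren type on every Carnot group and proved that its local boundedness implies strong unique continuation. They obtained this boundedness on M\'etivier groups and, on general groups, under an extra condition on the so-called discrepancy of the solution. A condition of this kind is also assumed in \cite{Ban} and \cite{AK}. Without it, both strong unique continuation and the boundedness of the frequency are posed as open problems in \cite{GR} and \cite{Ga23}.

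We solve both problems, affirmatively, on all Carnot groups of step two. We make no claim about groups of higher step.

The proof runs as follows. We lift the solution to the free group of step two and decompose it under the orthogonal group. On each component the iterated subelliptic estimate shows that the powers of the sub-Laplacian control the powers of a harmonic oscillator and of the central frequency (Section~\ref{S3}). This gives complex extensions along the horizontal lines (Section~\ref{S4}). Their domain is just large enough for the Gevrey bounds to imply uniqueness, so zeros of infinite order propagate along these lines (Section~\ref{S5}).

Besides the scheme of \cite{De,CD}, we borrow the addition of a variable (see the discussion in \cite{Ta}), the lifting to a free group \cite{RS}, complex dilations \cite{AC}, and the uniqueness argument of Watson and Nevanlinna for asymptotic series (see \cite{So}). The Ehrenpreis cutoffs of \cite{CD} are replaced here by the heat semigroup.

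\section{Notation, definitions and main results}

Constants denoted by $C$ or $c$ are positive and may change from line to line.

\begin{definition}
A distribution $u$ is an \emph{analytic vector} of $P$ in $\Omega$ if for every open set $\Omega'\Subset\Omega$ there is $C$ such that
\[
\|P^Nu\|_{L^2(\Omega')}\le C^{N+1}(2N)!,\qquad N=0,1,2,\dots
\]
We then write $u\in\mathscr A(\Omega;P)$.
\end{definition}

The analytic vectors are smooth; the argument is recalled in Section~\ref{S5}.

\begin{definition}
A smooth function $u$ is \emph{flat} at $p$ if $\partial^\alpha u(p)=0$ for every $\alpha$.
\end{definition}

By Taylor's formula this is the same as $\int_{|p'-p|<r}|u|^2\,dp'=O(r^N)$ for every $N$. Our main result is the following.

\begin{theorem}\label{Main}
Let $P$ be as in \eqref{P} and \eqref{H}, with $\Omega$ connected. If $u\in\mathscr A(\Omega;P)$ is flat at one point of $\Omega$, then $u\equiv0$.
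\end{theorem}

\begin{corollary}\label{Cor}
Let $u\in L^2_{\mathrm{loc}}(\Omega)$, $u\not\equiv0$, solve $Pu=\lambda u$ with $\lambda\in\mathbb C$. Then every zero of $u$ has finite order. The zero set is contained in a countable union of smooth hypersurfaces, and so has measure zero.
\end{corollary}

\subsection{The case when $P$ is the sub-Laplacian of a Carnot group}
Let $\G$ be a Carnot group of step two, with Lie algebra $V_1\oplus V_2$, exponential coordinates $(x,t)$ and dilations $\mathsf D_r(x,t)=(rx,r^2t)$. Let $X=(X_1,\dots,X_m)$ be any basis of $V_1$, regarded as left invariant fields. Then \eqref{H} holds. The solutions of $Pu=0$ are called \emph{harmonic}. For $\tau\in V_2^*$ let $J_\tau$ be the matrix with entries $\tau([X_j,X_k])$. One calls $\G$ a \emph{M\'etivier group} if $J_\tau$ is invertible for every $\tau\ne0$.

Let $Q=\dim V_1+2\dim V_2$ and let $\Gamma>0$ be the homogeneous fundamental solution of $P$, see \cite{Fo}. The gauge $\varrho=\Gamma^{1/(2-Q)}$ is homogeneous of degree one and smooth away from the origin. We put $B_r=\{\varrho<r\}$. The frequency of \cite{GR} is
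\[
\mathcal N(u,r)=\frac{r\int_{B_r}|Xu|^2\,dx\,dt}{\int_{\partial B_r}u^2\,|X\varrho|^2\,|\nabla\varrho|^{-1}\,dS}.
\]
It satisfies $\mathcal N(u,r)=\mathcal N(u\circ\mathsf D_r,1)$. We write the Taylor series of $u$ at the origin as $\sum_j p_j$, with $p_j\circ\mathsf D_r=r^jp_j$, and we let $\ord u$ be the least $j$ with $p_j\neq0$.

\begin{definition}
For $K\ge0$, $\mathscr H_K$ is the set of real harmonic functions in $B_2$ with \emph{doubling index} at most $K$, that is, with
$0<\sup_{B_2}|u|\le e^K\sup_{B_1}|u|$.
\end{definition}

By Theorem~\ref{Main}, a non-zero real harmonic function on a connected open set belongs to some $\mathscr H_K$ once any given point is moved to the origin and a dilation is applied.

\begin{theorem}\label{Freq}
Let $\G$ be a Carnot group of step two. For every $K$ there is $C_K$ such that, for all $u\in\mathscr H_K$ and $0<r\le1$,
\[
\ord u\le C_K,\qquad \sup_{B_{2r}}|u|\le C_K\sup_{B_r}|u|,\qquad \mathcal N(u,r)\le C_K .
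\]
\end{theorem}

The constant $C_K$ comes from a compactness argument and we give no upper bound for it. The next result shows that it cannot be polynomial in $K$, as it would be for the order of vanishing in the elliptic theory.

\begin{theorem}\label{Exp}
Let $\G$ be a Carnot group of step two which is not a M\'etivier group. There is $c>0$ such that for every large $K$ some $u\in\mathscr H_K$ has $\ord u\ge e^{cK}$.
\end{theorem}

Theorem~\ref{Main} also gives space-like uniqueness for the heat equation.

\begin{corollary}\label{Heat}
Let $\Omega\subset\G$ be open and connected, let $I$ be an open interval, and let $(\partial_s+P)u=0$ in $\Omega\times I$. If $s_0\in I$ and $u(\cdot,s_0)$ is flat at a point, then $u(\cdot,s_0)\equiv0$.
\end{corollary}

\begin{example}
Let $\mathbb H^1$ be the Heisenberg group. The groups $\mathbb H^1\times\R$ and $\mathbb H^1\times\mathbb H^1$, and the free groups of step two with at least three generators, are not M\'etivier groups. All the results above apply to them.
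\end{example}

\begin{example}
The operator $P=-\partial_x^2-\partial_y^2-x^2\partial_t^2$ of \cite{BG} satisfies \eqref{H}. For $y<1$ it annihilates
\[
u=\int_0^\infty\exp\big(\lambda(y-1)+\lambda^2(it-x^2/2)\big)\,d\lambda ,
\]
and $\partial_t^ku(0)=i^k(2k)!$. Hence no quasi-analytic Denjoy--Carleman class contains the solutions of $Pu=0$, and Theorem~\ref{Main} cannot be deduced from regularity in such a class.
\end{example}

\section{Basic estimate on the free group and its iterates}\label{S3}

Let $n\ge2$ and let $\mathfrak{so}(n)$ be the space of real antisymmetric matrices, with the scalar product $\langle\tau,t\rangle=\sum_{j<k}\tau_{jk}t_{jk}$ and the corresponding norm $|\tau|$. The operator norm of $\tau$ is at most $|\tau|$. The free group of step two is $\F=\R^n\times\mathfrak{so}(n)$, with the law
\[
(x,t)(x',t')=\big(x+x',\,t+t'+\tfrac12x\wedge x'\big),\qquad (x\wedge x')_{jk}=x_jx'_k-x_kx'_j .
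\]
For $g=(x,t)$ we set $|g|=(|x|^4+|t|^2)^{1/4}$. Put $T_{jk}=-T_{kj}=\partial/\partial t_{jk}$ for $j<k$, and $T_{jj}=0$. The left invariant generators and the sub-Laplacian are
\[
Y_k=\partial_{x_k}+\frac12\sum_jx_jT_{jk},\qquad L=-\sum_kY_k^2 .
\]
Let $\widehat v(x,\tau)=\int e^{-i\langle\tau,t\rangle}v(x,t)\,dt$. Under this transform $Y_k$ becomes $Y_k^\tau=\partial_{x_k}-\frac i2(\tau x)_k$, and $L$ becomes
\begin{equation}\label{Ltau}
L_\tau=H_\tau+i(\tau x)\cdot\nabla_x,\qquad H_\tau=-\Delta_x+\tfrac14|\tau x|^2 .
\end{equation}
We need the subelliptic estimate in the following form.

\begin{lemma}\label{Sub}
For every $\phi\in\mathscr S(\R^n)$ we have $|\tau|\,\|\phi\|\le n\|L_\tau\phi\|$, the norms being those of $L^2(\R^n)$.
\end{lemma}

\begin{proof}
The $Y_k^\tau$ are antisymmetric and $[Y^\tau_j,Y^\tau_k]=i\tau_{jk}$. Hence
\[
|\tau_{jk}|\,\|\phi\|^2\le2\|Y_j^\tau\phi\|\,\|Y_k^\tau\phi\|\le\|Y_j^\tau\phi\|^2+\|Y_k^\tau\phi\|^2 .
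\]
The sum over $j<k$ gives $|\tau|\,\|\phi\|^2\le n\langle L_\tau\phi,\phi\rangle$.
\end{proof}

The group $O(n)$ acts on $\F$ by the automorphisms $\rot\cdot(x,t)=(\rot x,\rot t\rot^{-1})$. They preserve $L$, the norm $|g|$ and the Lebesgue measure. Let $\pi$ be a continuous unitary representation of $O(n)$ on a finite dimensional Hilbert space $E$. We say that a function $v$ with values in $E$ is \emph{of type $\pi$} if $v(\rot\cdot g)=\pi(\rot)v(g)$ for all $\rot$ and $g$. Scalar operators act on such functions componentwise. We set
\[
\Lambda_\tau=H_\tau+|\tau| .
\]

\begin{proposition}\label{Iter}
There is $A\ge1$, depending only on $n$ and $\pi$, such that for every $v\in\mathscr S(\F;E)$ of type $\pi$, every $\tau$ and every $N$,
\begin{equation}\label{iter}
\|\Lambda_\tau^N\widehat v(\cdot,\tau)\|\le A^N\|L_\tau^N\widehat v(\cdot,\tau)\| .
\end{equation}
\end{proposition}

\begin{proof}
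We have $\widehat v(\rot x,\rot\tau\rot^{-1})=\pi(\rot)\widehat v(x,\tau)$. Take $\rot=e^{s\tau}$, which commutes with $\tau$, and differentiate at $s=0$. We find that $\widehat v(\cdot,\tau)$ belongs to
\[
\mathscr S_\tau=\{\phi\in\mathscr S(\R^n;E):\ (\tau x)\cdot\nabla\phi=d\pi(\tau)\phi\}.
\]
The function $|\tau x|^2$ is invariant under the rotations $e^{s\tau}$, so $H_\tau$ commutes with $(\tau x)\cdot\nabla$. Therefore $\Lambda_\tau$ and $L_\tau$ commute, and both map $\mathscr S_\tau$ into itself.

Choose $C_\pi$ with $\|d\pi(\tau)\|\le C_\pi|\tau|$. For $\phi\in\mathscr S_\tau$, \eqref{Ltau} and Lemma~\ref{Sub} give
\[
\|\Lambda_\tau\phi\|\le\|L_\tau\phi\|+(C_\pi+1)|\tau|\,\|\phi\|\le A\|L_\tau\phi\|,\qquad A=1+n(C_\pi+1).
\]
Applying this to $\Lambda_\tau^{N-1}\phi$ we get $\|\Lambda_\tau^N\phi\|\le A\|\Lambda_\tau^{N-1}L_\tau\phi\|$. Now \eqref{iter} follows by induction on $N$.
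\end{proof}

\section{Estimates in the complex domain along the horizontal lines}\label{S4}

We use the following known facts, see \cite{Fo}, \cite[Chapter 1]{FS} and \cite[Chapter IV]{VSC}. The operator $L$ is non-negative and essentially self-adjoint on $C_0^\infty(\F)$. One has $e^{-sL}f(g)=\int f(g')h_s(g'^{-1}g)\,dg'$, where $h_s\in\mathscr S(\F)$ and
\begin{equation}\label{gauss}
0\le h_s(g)\le Cs^{-n^2/2}e^{-c|g|^2/s},\qquad s>0 .
\end{equation}
In this section $\pi$ and a unit vector $\omega\in\R^n$ are fixed, and $A$ is the constant of Proposition~\ref{Iter}. For $0<a\le1$ we put
\[
\Sigma_a=\{\zeta\in\mathbb C:\ \re\zeta^2>-a\},\qquad \nu=n^2/4 .
\]

\subsection{Estimate for the heat flow}

\begin{proposition}\label{Ext}
Let $f\in C_0^\infty(\F;E)$ be of type $\pi$ and let $w_a=e^{-2AaL}f$, $0<a\le1$. Then $\R\ni\zeta\mapsto w_a(\zeta\omega,0)$ extends holomorphically to $\Sigma_a$, and there
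\begin{equation}\label{ext}
|w_a(\zeta\omega,0)|\le Ca^{-\nu}e^{(\im\zeta)^2/a}\|f\|_{L^2(\F)},
\end{equation}
with $C$ independent of $a$.
\end{proposition}

\begin{proof}
The function $w_a$ is of type $\pi$ and belongs to $\mathscr S(\F;E)$. By the spectral theorem, $\|L^Nw_a\|\le N!\,(2Aa)^{-N}\|f\|$. Proposition~\ref{Iter} and Plancherel's theorem then give
\[
\frac{a^N}{N!}\,\|\Lambda_\tau^N\widehat w_a\|_{L^2(dx\,d\tau)}\le C\,2^{-N}\|f\| .
\]
So $\psi=\sum_Na^N\Lambda_\tau^N\widehat w_a/N!$ satisfies $\|\psi\|_{L^2(dx\,d\tau)}\le C\|f\|$. For almost every $\tau$ the series converges absolutely in $L^2(dx)$, and its sum is $e^{a\Lambda_\tau}\widehat w_a(\cdot,\tau)$. For these $\tau$,
\[
\widehat w_a(\cdot,\tau)=e^{-a|\tau|}e^{-aH_\tau}\psi(\cdot,\tau).
\]
Let $\mathcal K^\tau_a(x,y)$ be the kernel of $e^{-aH_\tau}$. Fourier inversion gives, for real $\zeta$,
\begin{equation}\label{rep}
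w_a(\zeta\omega,0)=(2\pi)^{-n(n-1)/2}\iint e^{-a|\tau|}\,\mathcal K_a^\tau(\zeta\omega,y)\,\psi(y,\tau)\,dy\,d\tau .
\end{equation}
The integrand is entire in $\zeta$. For $\zeta\in\Sigma_a$, Lemma~\ref{Mehler} in the Appendix bounds the integral of its modulus by
\[
Ca^{-n/4}e^{(\im\zeta)^2/(4a)}\int e^{-3a|\tau|/4}\|\psi(\cdot,\tau)\|\,d\tau .
\]
By the Cauchy--Schwarz inequality the last integral is at most $Ca^{-n(n-1)/4}\|f\|$. This proves \eqref{ext}. The theorems of Fubini and Morera show that \eqref{rep} is holomorphic in $\Sigma_a$.
\end{proof}

\subsection{Decomposition of a solution of type $\pi$}

\begin{proposition}\label{Dec}
Let $U$ be of type $\pi$ with $LU=0$ in $\{|g|<\rho\}$, and let $0<\delta<\rho$. Then
\[
U(\zeta\omega,0)=\int_0^1F_a(\zeta)\,da,\qquad -\delta\le\zeta\le\delta,
\]
where $F_a$ is holomorphic in $\Sigma_a$ and measurable in $a$. Moreover there are $C_0,c_0>0$, independent of $a$, such that
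\begin{align}
|F_a(\zeta)|&\le C_0\,a^{-\nu}e^{(\im\zeta)^2/a}, &&\zeta\in\Sigma_a,\label{F1}\\
|F_a(\zeta)|&\le C_0\,e^{-c_0/a}, &&-\delta\le\zeta\le\delta .\label{F2}
\end{align}
\end{proposition}

\begin{proof}
Take an $O(n)$-invariant $\chi\in C_0^\infty(\{|g|<\rho\})$ equal to $1$ near $\{|g|\le\delta\}$. Then $V=\chi U$ and $LV$ are of type $\pi$, and
\[
V=e^{-2AL}V+2A\int_0^1e^{-2AaL}LV\,da .
\]
This holds pointwise, both sides being continuous. We set
\[
F_a(\zeta)=2A\,(e^{-2AaL}LV)(\zeta\omega,0)+2\cdot\mathbf 1_{[1/2,1]}(a)\,(e^{-2AL}V)(\zeta\omega,0).
\]
Proposition~\ref{Ext} gives the holomorphic extension and \eqref{F1}. Since $LV$ vanishes near $\{|g|\le\delta\}$, \eqref{gauss} gives \eqref{F2} for the first term. The second term is bounded for real $\zeta$ and vanishes for $a<1/2$, so it satisfies \eqref{F2} too. Finally, $F_a(\zeta)$ is piecewise continuous in $a$ for real $\zeta$, and hence for complex $\zeta$ by Vitali's theorem.
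\end{proof}

\section{Quasi-analyticity of the analytic vectors of $P$}\label{S5}

We first prove a uniqueness result in one variable. From it we obtain the propagation of flatness on $\F$, and then the main theorem.

\begin{proposition}\label{QA}
Let $F_a$, $0<a\le1$, be holomorphic in $\Sigma_a$, measurable in $a$, and satisfy \eqref{F1} and \eqref{F2}. Let $F=\int_0^1F_a\,da$ on $[-\delta,\delta]$. If $F(\zeta)=O(|\zeta|^N)$ as $\zeta\to0$ for every $N$, then $F=0$ on $(-\delta,\delta)$.
\end{proposition}

\begin{proof}
We may suppose that $F_a$ is scalar. Let $\theta$ be the constant of Lemma~\ref{Two} in the Appendix, and put $\kappa=\theta c_0$.

\smallskip
\textbf{Step 1: analyticity away from the origin.}
Let $\zeta_0$ be real, $0<|\zeta_0|<\delta$. Take a disc with center $\zeta_0$ and radius $r$, contained in $\{\re\zeta^2>0,\ |\zeta|<\delta\}$, with $r^2\le\kappa/2$. Apply Lemma~\ref{Two}(i) with $M=C_0a^{-\nu}e^{r^2/a}$ and $\varepsilon=e^{-c_0/a}$. We get
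\[
|F_a(\zeta)|\le C_0a^{-\nu}e^{-\kappa/(2a)},\qquad|\zeta-\zeta_0|\le r/2 .
\]
So $F$ is real analytic on $(-\delta,0)$ and on $(0,\delta)$. It is therefore enough to show that $F$ vanishes near $0$, and for this we may assume $\delta\le1$.

Define $G_a(\zeta^2)$ to be either $F_a(\zeta)+F_a(-\zeta)$ or $\zeta\,(F_a(\zeta)-F_a(-\zeta))$. In both cases $G_a$ is holomorphic in the half plane $\re\sigma>-a$, and
\begin{equation}\label{G}
|G_a(\sigma)|\le Ca^{-\nu}e^{2|\sigma|/a}\quad(\re\sigma>-a),\qquad
|G_a(\sigma)|\le Ce^{-c_0/a}\quad(0\le\sigma\le\delta^2).
\end{equation}
The function $G=\int_0^1G_a\,da$ is $O(\sigma^N)$ for every $N$ as $\sigma\to0^+$. We must show that it vanishes for small $\sigma>0$. We fix
\[
b=\delta^2/2,\qquad\beta=1+2/b,\qquad R=\max\big\{2\beta/\delta^2,\ \beta(8\beta+1)/\kappa\big\},
\]
and we work in the disc
\[
\mathcal D=\{\sigma:\ \re\sigma>R|\sigma|^2\}=\{\sigma\neq0:\ \re(1/\sigma)>R\}.
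\]
It is tangent to the imaginary axis at $0$, and $|\sigma|<1/R$ in it.

\smallskip
\textbf{Step 2: estimate for $a$ large with respect to $|\sigma|$.}
By \eqref{G} and Lemma~\ref{Two}(i), applied in the disc $|\sigma|<\delta^2a$,
\begin{equation}\label{large}
|G_a(\sigma)|\le Ca^{-\nu}e^{-\kappa/a}\le Ce^{-\kappa/(2a)},\qquad|\sigma|\le ba .
\end{equation}
Hence the Taylor coefficients $\gamma_j(a)$ of $G_a$ at $0$ satisfy
\begin{equation}\label{coef}
|\gamma_j(a)|\le C(ba)^{-j}e^{-\kappa/(2a)} .
\end{equation}

\smallskip
\textbf{Step 3: estimate for $a$ small with respect to $|\sigma|$.}
Let $\sigma\in\mathcal D$ and $a\le2|\sigma|/b$. Put $r=|\sigma+a|$, so that $a\le r\le\beta|\sigma|\le\delta^2/2$. We apply Lemma~\ref{Two}(ii) to $h(z)=G_a(z-a)$.

On the half disc $\{|z|<3r,\ \re z>0\}$ we have $|z-a|\le4r$, and so $|h|\le Ca^{-\nu}e^{8r/a}$. For $z\in[r,2r]$ we have $z-a\in[0,\delta^2]$, and so $|h|\le Ce^{-c_0/a}$. At the point $z=\sigma+a$ we obtain
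\[
|G_a(\sigma)|\le Ca^{-\nu}\exp\Big(\frac{8\beta|\sigma|}{a}-\frac\kappa a\cdot\frac{R|\sigma|^2+a}{\beta|\sigma|}\Big)
\le Ca^{-\nu}e^{-|\sigma|/a}\,e^{-\kappa/(\beta|\sigma|)},
\]
by the choice of $R$. Since $a^{-\nu}e^{-|\sigma|/a}\le C|\sigma|^{-\nu}$, we conclude that
\begin{equation}\label{small}
|G_a(\sigma)|\le Ce^{-\kappa/(2\beta|\sigma|)},\qquad\sigma\in\mathcal D,\quad a\le2|\sigma|/b .
\end{equation}

\smallskip
\textbf{Step 4: conclusion.}
By \eqref{large} and \eqref{small} the $G_a$ are uniformly bounded in $\mathcal D$. Hence $G$ extends holomorphically from $(0,1/R)$ to $\mathcal D$.

Let $\sigma\in\mathcal D$ and $q=|\sigma|/(ba)$. If $q\le1/2$, we use \eqref{coef} and $\sum_{j\ge N}q^j\le2q^N$. If $q>1/2$, we use \eqref{small}, \eqref{coef} and $\sum_{j<N}q^j\le2(2q)^N$. In both cases
\[
\Big|G_a(\sigma)-\sum_{j<N}\gamma_j(a)\sigma^j\Big|\le C\Big(\frac{2|\sigma|}{ba}\Big)^Ne^{-\kappa/(2a)}+Ce^{-\kappa/(2\beta|\sigma|)},
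\]
with $C$ independent of $N$. We apply $e^{-y}\le N!\,y^{-N}$ to both exponentials and integrate in $a$. This gives
\begin{equation}\label{asym}
\Big|G(\sigma)-\sum_{j<N}\sigma^j\int_0^1\gamma_j(a)\,da\Big|\le C_1^{N+1}N!\,|\sigma|^N,\qquad\sigma\in\mathcal D,\quad N\ge0 .
\end{equation}
As $G$ vanishes to infinite order along the positive axis, all the coefficients $\int_0^1\gamma_j\,da$ are zero. Dividing \eqref{asym} by $N!\,(2C_1|\sigma|)^N$ and summing over $N$, we find
\[
|G(1/w)|\le2C_1e^{-|w|/(2C_1)},\qquad\re w>R .
\]
A bounded holomorphic function $h\not\equiv0$ in $\re w>R$ satisfies
\[
\int_\R\frac{\log|h(R+1+iy)|}{1+y^2}\,dy>-\infty .
\]
For $h(w)=G(1/w)$ this integral is $-\infty$. Hence $G\equiv0$ in $\mathcal D$.
\end{proof}

\begin{proposition}\label{Prop}
Let $Lu=0$ in $\{|g|<\rho\}\subset\F$ and let $u$ be flat at the origin. Then $u$ is flat at every point $(x,0)$ with $|x|<\rho$. Moreover $u$ vanishes near the origin.
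\end{proposition}

\begin{proof}
For $\pi$ as above and $e\in E$, set
\[
U(g)=\int_{O(n)}u(\rot\cdot g)\,\pi(\rot)^{-1}e\,d\rot .
\]
This function is of type $\pi$, solves $LU=0$ in $\{|g|<\rho\}$ and is flat at the origin. By Propositions~\ref{Dec} and \ref{QA}, $U(x,0)=0$ for $|x|<\rho$. The constants in those propositions depend on $\pi$, but the set $|x|<\rho$ does not. Thus all the Fourier coefficients of the continuous function $\rot\mapsto u(\rot x,0)$ vanish. By the Peter--Weyl theorem, $u(x,0)=0$.

Let $Z$ be a right invariant differential operator. It commutes with $L$, so $Zu$ satisfies the same hypotheses as $u$. Hence $Zu(x,0)=0$ for $|x|<\rho$. The right invariant fields span every tangent space, and the first assertion follows.

Choose a neighborhood $W$ of the origin and $\rho'>0$ such that $|g'g''|<\rho$ whenever $g'\in W$ and $|g''|<\rho'$. By left invariance, if $u$ is flat at $g'\in W$, then it is flat at $g'(x,0)$ for all $|x|<\rho'$. Now
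\[
(x,0)(x',0)(-x,0)(-x',0)=(0,x\wedge x').
\]
Taking $x$ and $x'$ along the coordinate axes, we see that every $g\in\F$ is a product of $1+2n(n-1)$ elements $(x,0)$ with $|x|\le|g|$. If $|g|$ is small, then $|g|<\rho'$ and all the partial products lie in $W$. So $u$ is flat at each of them in turn, and $u(g)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $\Omega'\Subset\Omega$ be open. For small $|y|$ the power series
\[
\widetilde u(\cdot,y)=\sum_{N\ge0}\frac{y^{2N}}{(2N)!}P^Nu
\]
converges in $L^2(\Omega')$, and $(P-\partial_y^2)\widetilde u=0$. Put $n=m+1$ and $X_n=\partial_y$. The fields $X_1,\dots,X_n$ satisfy \eqref{H} in $\Omega\times\R$. By H\"ormander's theorem \cite{Ho}, $\widetilde u$ is smooth, and so is $u$.

Suppose that $u$ is flat at $p\in\Omega'$. On $y=0$ we have $\partial_y^{2N}\widetilde u=P^Nu$ and $\partial_y^{2N+1}\widetilde u=0$. So $\widetilde u$ is flat at $(p,0)$. Near the origin of $\F$ define
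\[
\Phi(x,t)=\exp\Big(\sum_jx_jX_j+\sum_{j<k}t_{jk}[X_j,X_k]\Big)(p,0).
\]
By \eqref{H}, $Y_j\mapsto X_j$ extends to a homomorphism of Lie algebras. By Lie's theorem it integrates to a local right action of $\F$, and $\Phi$ is the orbit map of $(p,0)$. Hence $Y_j(v\circ\Phi)=(X_jv)\circ\Phi$ for every smooth $v$.

Thus $\widetilde u\circ\Phi$ is annihilated by $L$ and is flat at the origin. By Proposition~\ref{Prop} it vanishes near the origin. By the second condition in \eqref{H}, $\Phi$ is a submersion there. So $\widetilde u$ vanishes near $(p,0)$, and $u$ vanishes near $p$. The set of points at which $u$ is flat is therefore open. It is also closed, and $\Omega$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
Since $P^Nu=\lambda^Nu$, Theorem~\ref{Main} applies. So at each zero $p$ of $u$ there is a function $v$ of the form $\re\partial^\alpha u$ or $\im\partial^\alpha u$ with $v(p)=0$ and $dv(p)\ne0$. The countably many sets $\{v=0,\ dv\ne0\}$ are smooth hypersurfaces.
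\end{proof}

\begin{proof}[Proof of Corollary~\ref{Heat}]
Let $d_c$ be the Carnot--Carath\'eodory distance. The operator $\partial_s+P$ is hypoelliptic by \cite{Ho}. The closed graph theorem, translations and dilations give
\[
|\partial_su(g,s)|\le Cr^{-2}\sup\{|u(g',s')|:\ d_c(g,g')<r,\ |s-s'|<r^2\}
\]
for every solution in this cylinder. Apply this $N$ times, with $r=r_0/N$ and $r_0$ small. On compact sets we obtain $|P^Nu|=|\partial_s^Nu|\le C^{N+1}N^{2N}$. So $u(\cdot,s_0)\in\mathscr A(\Omega;P)$ and Theorem~\ref{Main} applies.
\end{proof}

\section{Frequency and order of vanishing of the harmonic functions}

\subsection{Proof of Theorem~\ref{Freq}}
Let $\mathscr H^1_K=\{u\in\mathscr H_K:\sup_{B_1}|u|=1\}$. By hypoellipticity, the topologies of $C^0(B_2)$ and $C^\infty(B_2)$ agree on harmonic functions. Hence $\mathscr H_K^1$ is compact in $C^\infty(B_2)$. The ball $B_2$ is connected, so by Theorem~\ref{Main} no element of $\mathscr H^1_K$ is flat at the origin. By compactness there are $k$ and $c$, depending only on $K$, such that
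\[
\sum_{j\le k}\sup_{B_1}|p_j|\ge c,\qquad u\in\mathscr H^1_K .
\]
In particular $\ord u\le k$.

Put $S(r)=\sum_{j\le k}r^j\sup_{B_1}|p_j|$, so that $S(r)\ge cr^k$ for $r\le1$. All norms on a finite dimensional space are equivalent, so $\sup_{B_r}|\sum_{j\le k}p_j|$ is comparable to $S(r)$. By Taylor's formula, $|u-\sum_{j\le k}p_j|\le Cr^{k+1}$ on $B_r$ for small $r$, uniformly on $\mathscr H_K^1$. Hence there is $r_0=r_0(K)\le1/2$ such that
\[
C^{-1}S(r)\le\sup_{B_r}|u|\le CS(r),\qquad0<r\le2r_0 .
\]
Since $S(2r)\le2^kS(r)$, the doubling inequality holds for $r\le r_0$. For $r_0\le r\le1$ it follows from $\sup_{B_r}|u|\ge cr_0^k$ and $\sup_{B_2}|u|\le e^K$.

The doubling inequality says that $u\circ\mathsf D_r\in\mathscr H_{K'}$ for all $r\le1$, with $K'$ depending only on $K$. So it remains to bound $\mathcal N(v,1)$ on the compact set $\mathscr H^1_{K'}$. The numerator and the denominator are continuous in $v$, and we only have to check that the denominator never vanishes.

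The zero set of $X\varrho$ has empty interior in $\partial B_1$. Otherwise $X\varrho$ would vanish on a dilation invariant open set, on which $\varrho$ would be locally constant by \eqref{H}; this contradicts its homogeneity. If the denominator were zero, we would therefore have $v=0$ on $\partial B_1$. By the maximum principle \cite{Bo}, $v=0$ in $B_1$, which is impossible. \qed

\subsection{Proof of Theorem~\ref{Exp}}
Choose $\tau\ne0$ such that $J=J_\tau$ is singular, and a unit vector $e\in\ker J$. Since $V_2=[V_1,V_1]$, we have $J\ne0$. Put $S=(-J^2)^{1/2}$ and normalize $\tau$ so that $\operatorname{tr}S=2$. On functions of the form $e^{i\lambda^2\tau(t)}\phi(x)$, the operator $P$ acts as in \eqref{Ltau}, with the matrix $\lambda^2J$. We claim that, for $\lambda\in\R$,
\[
\phi_\lambda(x,t)=\exp\Big(\lambda\,e\cdot x+\lambda^2\big(i\tau(t)-\tfrac14Sx\cdot x\big)\Big)
\]
is harmonic. Indeed, it is annihilated by $(Jx)\cdot\nabla$. The Gaussian factor contributes the eigenvalue $\frac12\lambda^2\operatorname{tr}S=\lambda^2$, and the factor $\exp(\lambda e\cdot x)$ contributes $-\lambda^2$.

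Let $\alpha=\sup_{B_2}|x|$, so that $|\phi_\lambda|\le e^{\alpha|\lambda|}$ in $B_2$. Fix $(0,t_0)\in B_1$ with $\gamma=\tau(t_0)>0$. For an integer $M\ge2$ put
\[
\varepsilon_M=\inf_p\ \sup_{\lambda\in\R}\ e^{-\alpha|\lambda|}\,|\cos(\gamma\lambda^2)-p(\lambda)| ,
\]
where $p$ runs over the real polynomials of degree less than $M$. By the theorems of Hahn--Banach and Riesz, there is a real measure $\mu$ on $\R$ with
\[
\int e^{\alpha|\lambda|}\,d|\mu|\le1,\qquad\int\lambda^j\,d\mu=0\quad(0\le j<M),\qquad\int\cos(\gamma\lambda^2)\,d\mu=\varepsilon_M .
\]
The function $u_M=\re\int\phi_\lambda\,d\mu(\lambda)$ is harmonic in $\{|x|<\alpha\}\supset B_2$. It satisfies $|u_M|\le1$ and $u_M(0,t_0)=\varepsilon_M$. The term of degree $j$ in the Taylor series of $\phi_\lambda$ is $\lambda^j$ times a fixed polynomial, so $\ord u_M\ge M$. It is therefore enough to prove
\begin{equation}\label{eps}
\varepsilon_M\ge M^{-C},
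\end{equation}
for then $u_M\in\mathscr H_K$ whenever $2\le M\le e^{K/C}$. The slowness of polynomial approximation with the weight $e^{-|\lambda|}$ is classical, see \cite{FGR}. We prove \eqref{eps} directly.

Let $\ell\ge1$ be such that $e^{-\alpha\ell}\le1/2$, and suppose that some $p$ makes the supremum above smaller than $e^{-\alpha\ell}$. Then
\[
p(0)\ge\tfrac12,\qquad|p(\lambda)|\le2e^{\alpha|\lambda|}\ \text{ on }\R,\qquad|p(\lambda)-\cos(\gamma\lambda^2)|<1\ \text{ on }[0,\ell].
\]
By the last inequality, $p$ has at least $\gamma\ell^2/\pi-1$ zeros in $[0,\ell]$. By the second one on $[-M,M]$ and Chebyshev's inequality for polynomials, $|p(\lambda)|\le2e^{\alpha M}(2|\lambda|/M)^M$ for real $|\lambda|\ge M$. So on the whole real line
\[
\log|p(\lambda)|\le\log2+C\Psi(|\lambda|),\qquad\Psi(y)=M\log(1+y/M).
\]
The function $\Psi$ is increasing and concave, and $\Psi(0)=0$. Hence, for $|\xi+i\eta|\le2\ell$ and $y\in\R$, we have $\Psi(|\xi+\eta y|)\le2\ell\,\Psi(1+|y|)$. The Poisson inequality in a half plane now gives
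\begin{align*}
\log|p(\xi+i\eta)|&\le\frac1\pi\int_\R\frac{\log|p(\xi+\eta y)|}{1+y^2}\,dy\\
&\le\log2+C\ell\int_\R\frac{\Psi(1+|y|)}{1+y^2}\,dy\le C\ell\log M .
\end{align*}
By Jensen's formula in the disc of radius $2\ell$, $p$ has at most $C\ell\log M$ zeros of modulus at most $\ell$. Comparing the two counts, we get $\ell\le C\log M$. This proves \eqref{eps}. \qed

\section{Appendix}

We prove here the two elementary estimates used in Sections~\ref{S4} and \ref{S5}. The first comes from Mehler's formula, the second from the two constants theorem.

\begin{lemma}\label{Mehler}
The kernel $\mathcal K_a^\tau(x,y)$ of $e^{-aH_\tau}$ is entire in $x$. If $\omega\in\R^n$, $|\omega|=1$, and $\zeta\in\Sigma_a$, then
\[
\|\mathcal K_a^\tau(\zeta\omega,\cdot)\|_{L^2(\R^n)}\le(8\pi a)^{-n/4}\exp\Big(\frac{a|\tau|}4+\frac{(\im\zeta)^2}{4a}\Big).
\]
\end{lemma}

\begin{proof}
In suitable real orthonormal coordinates, $H_\tau=\sum_j(-\partial_j^2+\mu_j^2x_j^2/4)$ with $0\le\mu_j\le|\tau|$. By Mehler's formula, $\mathcal K_a^\tau(x,y)$ is the product over $j$ of
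\[
\Big(\frac{\mu_j}{4\pi\sinh a\mu_j}\Big)^{1/2}\exp\Big(-\frac{\mu_j}4\tanh\frac{a\mu_j}2\,(x_j^2+y_j^2)-\frac{\mu_j(x_j-y_j)^2}{4\sinh a\mu_j}\Big),
\]
where $\mu/\sinh a\mu$ is read as $1/a$ when $\mu=0$. The semigroup law extends analytically to complex points. It gives $\|\mathcal K_a^\tau(z,\cdot)\|^2=\mathcal K_{2a}^\tau(z,\bar z)$ for $z\in\mathbb C^n$. For $z=\zeta\omega$ we have
\[
z_j^2+\bar z_j^2=2\omega_j^2\re\zeta^2\ge-2a\omega_j^2,\qquad(z_j-\bar z_j)^2=-4\omega_j^2(\im\zeta)^2 .
\]
Since $\tanh a\mu\le1$ and $\mu/\sinh2a\mu\le1/(2a)$, it follows that
\[
\mathcal K_{2a}^\tau(z,\bar z)\le(8\pi a)^{-n/2}\exp\Big(\frac{a|\tau|}2+\frac{(\im\zeta)^2}{2a}\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{Two}
There is an absolute constant $\theta>0$ with the following properties. Let $r,M>0$ and $0<\varepsilon\le1$.
\begin{itemize}
\item[(i)] Let $h$ be holomorphic in $\{|z|<r\}$, with $|h|\le M$ there and $|h|\le M\varepsilon$ on $[0,r/2]$. Then $|h(z)|\le M\varepsilon^\theta$ for $|z|\le r/2$.
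\item[(ii)] Let $h$ be holomorphic in $\{|z|<3r,\ \re z>0\}$, with $|h|\le M$ there and $|h|\le M\varepsilon$ on $[r,2r]$. Then $|h(z)|\le M\varepsilon^{\theta\re z/r}$ for $|z|=r$, $\re z>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $r=1$. In each case let $v$ be the harmonic measure of the segment. It is continuous on the closed domain, harmonic off the segment, equal to $1$ on the segment and equal to $0$ on the outer boundary. The maximum principle gives $|h|\le M\varepsilon^{v}$.

The function $v$ is positive in the open domain, which proves (i). In case (ii), $v$ extends harmonically across the imaginary axis near $\pm i$, and $\partial v/\partial(\re z)>0$ at these points by Hopf's lemma. Hence $v(z)\ge\theta\re z$ on the half circle $|z|=1$, $\re z>0$.
\end{proof}

\end{document}
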